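\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\heat}{\square}
\newcommand{\rrm}{r_{\mathrm{Rm}}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\FS}{\mathrm{FS}}
\newcommand{\mass}{\mathbf{M}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}

\title{Intrinsic fiber diameters and Sobolev inequalities\\
on subvarieties along the K\"ahler--Ricci flow}
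\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that at a finite-time singularity of the K\"ahler--Ricci flow on a
compact K\"ahler manifold, every positive-dimensional fiber of the associated
contraction has intrinsic diameter comparable to $\sqrt{T-t}$. The fibers may
be singular or reducible, and the singularity may be of Type~II. The estimate
follows from a Michael--Simon Sobolev inequality that holds with a single
constant on all complex submanifolds, in every codimension, up to the singular
time.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $(X,\omega_t)_{t\in[0,T)}$ be a K\"ahler--Ricci flow on a compact connected
K\"ahler manifold of complex dimension $n\ge2$, with maximal time $T<\infty$.
We write $g_t$ for the Riemannian metric and $\rho_t$ for the Ricci form, and
normalize time so that
\begin{equation}\label{eq:flow}
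  \partial_t\omega_t=-2\rho_t,\qquad \partial_tg_t=-2\Ric_{g_t}.
\end{equation}
The base-point-free theorem of Hacon--Xie \cite[Theorem~1.4]{HX} provides a
normal compact K\"ahler space $(Y,\eta)$ and a surjective holomorphic map
$\Phi:X\to Y$ with connected fibers such that
\begin{equation}\label{eq:class}
  [\omega_t]=[\theta]+4\pi(T-t)\,c_1(X),\qquad \theta=\Phi^*\eta.
\end{equation}
By Jian--Song \cite[Theorem~1.1 and Proposition~2.1]{JS1}, the scalar curvature
$R$ and the form $\theta$ satisfy
\begin{equation}\label{eq:typeI}
  -C\le R\le\frac{C}{T-t},\qquad 0\le\theta\le C\omega_t .
\end{equation}
No such bound holds in general for the full curvature tensor, as the examples
of Li--Tian--Zhu \cite{LTZ} show.

\subsection{Intrinsic diameters of the fibers}

A fiber $X_y=\Phi^{-1}(y)$ carries two natural distances. One is the
restriction of the distance $d_t$ of $(X,g_t)$. The other is the intrinsic
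distance $d_{y,t}\ge d_t$, the infimum of the $g_t$-lengths of rectifiable paths
contained in $X_y$. By \eqref{eq:class}, a $k$-dimensional component of $X_y$ has
volume proportional to $(T-t)^k$, so the expected size of a fiber is
$\sqrt{T-t}$. When $Y$ is a point, the two distances coincide and this is
Perelman's diameter estimate; see \cite{SesumTian}.

For projective bundles, Song--Sz\'ekelyhidi--Weinkove \cite{SSW} bounded the
fiber diameters by $C(T-t)^{1/3}$, and the exponent $1/2$ was conjectured; see
Fong \cite{Fong}. Smaller exponents were obtained for certain Fano bundles by
Fu--Zhang \cite{FuZhang} and Shen \cite{Shen}. For a general contraction, the
rate $\sqrt{T-t}$ in the \emph{ambient} distance was conjectured by
Jian--Song--Tian \cite[Conjecture~1.1]{JST} and proved by Jian--Song
\cite[Theorem~1.1]{JS2}. Jian--Song \cite[Theorem~1.2]{JSb} also obtained this
rate in the \emph{intrinsic} distance for Fano bundles whose fiber is
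K\"ahler--Einstein, together with a Type~I bound for the full curvature tensor,
and they indicate there that the curvature bound extends to soliton fibers.
To our knowledge, when $\dim Y>0$ the sharp intrinsic estimate has been
available only in the presence of such a curvature bound. We prove it for
every flow and every fiber.

\begin{theorem}\label{thm:fibers}
There is a constant $C$, depending only on the flow, such that for all
$t\in[0,T)$ and all $y\in Y$ with $\dim X_y>0$,
\begin{equation}\label{eq:fibers}
  C^{-1}\sqrt{T-t}\le\diam(X_y,d_t)\le\diam(X_y,d_{y,t})\le C\sqrt{T-t}.
\end{equation}
The upper bound also holds for the Riemannian diameter of the regular part of
each irreducible component of $X_y$. Moreover, the family of all rescaled
fibers $(X_y,(T-t)^{-1/2}d_{y,t})$ is precompact in the Gromov--Hausdorff
topology.
\end{theorem}

The ambient estimate and the volume of a fiber do not by themselves exclude
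long thin tubes inside the fiber. Such tubes are usually ruled out by the
monotonicity formula for minimal submanifolds. That formula needs an upper
bound for the ambient sectional curvature, which is not available here.

\subsection{Sobolev inequalities on complex subvarieties}

The Sobolev inequality of Michael--Simon \cite{MS} was extended to Riemannian
ambient spaces by Hoffman--Spruck \cite{HS} under an upper sectional curvature
bound, by Brendle \cite{Brendle} under nonnegative sectional curvature, and by
Ma--Wu \cite{MaWu} under nonnegative intermediate Ricci curvature. Along the
normalized flow on a Fano manifold, Tian--Zhang \cite{TianZhang} proved a uniform
isoperimetric inequality for the manifold itself. The next theorem shows that
the complex submanifolds of $(X,g_t)$ satisfy the inequality one would expect
from a Type~I bound on the full curvature tensor, even when that bound fails.

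\begin{theorem}\label{thm:sobolev}
There is a constant $C$, depending only on the flow, with the following
property. Let $M$ be a complex manifold of dimension $k\ge1$, holomorphically
immersed in $X$ and equipped with the metric induced by $g_t$, $t\in[0,T)$. Then
every $u\in C_c^\infty(M)$ satisfies
\begin{equation}\label{eq:sobolev}
  \Bigl(\int_M|u|^{\frac{2k}{2k-1}}\Bigr)^{\frac{2k-1}{2k}}
  \le C\int_M\Bigl(|\nabla u|+\frac{|u|}{\sqrt{T-t}}\Bigr).
\end{equation}
\end{theorem}

The submanifold need not be complete, and $C$ does not depend on its degree,
volume or topology. Taking $u=1$ on a smooth fiber of positive dimension shows
that the factor $(T-t)^{-1/2}$ cannot be improved.

\begin{corollary}\label{cor:subvariety}
There is a constant $C$, depending only on the flow, such that the following
holds. Let $Z\subset X$ be an irreducible analytic subset of dimension $k\ge1$,
and give its regular part $Z_\reg$ the Riemannian metric induced by $g_t$. Then
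every intrinsic ball in $Z_\reg$ of radius $r\le\sqrt{T-t}$ has volume at least
$C^{-1}r^{2k}$, and
\begin{equation}\label{eq:diam-vol}
  \diam(Z_\reg,g_t)\le C\,(T-t)^{\frac12-k}\Vol_t(Z).
\end{equation}
\end{corollary}

For a polarized flow the constant depends only on bounds for the scalar
curvature and for Perelman's entropy $\mu$.

\begin{theorem}\label{thm:polarized}
Let $(X,\omega_t)_{t\in[-2,0]}$ be a K\"ahler--Ricci flow on a compact connected
K\"ahler manifold of dimension $n\ge2$ such that
\begin{equation}\label{eq:A1}
  |R|\le A\quad\text{on }X\times[-2,0],\qquad
  \inf_{0<\tau\le4}\mu(g_{-2},\tau)\ge-A .
\end{equation}
Suppose that $[\omega_0]=2\pi c_1(L)$ for a line bundle $L$. Then, for every
holomorphically immersed $M$ of dimension $k\ge1$ in $(X,g_0)$ and every
$u\in C_c^\infty(M)$,
\[
  \Bigl(\int_M|u|^{\frac{2k}{2k-1}}\Bigr)^{\frac{2k-1}{2k}}
  \le C(n,A)\int_M\bigl(|\nabla u|+|u|\bigr).
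\]
\end{theorem}

The polarization cannot be dropped. Ricci-flat metrics on a Kummer surface that
degenerate to the flat orbifold satisfy \eqref{eq:A1} uniformly, and the
inequality fails for $u=1$ on a shrinking $(-2)$-curve.

The proofs have two steps. In the first, we show that for every $m\ge1$ a
bounded power of $L^m$ has a smooth section of norm one at a prescribed point
and with gradient $O(\sqrt m)$; see Proposition~\ref{prop:sections}. This is a
non-holomorphic version of the partial $C^0$ estimate, uniform in the scale. For
holomorphic sections, compare \cite[Section~8]{JST} and \cite[Section~6]{JS2} at
the Type~I scale, and K.~Zhang \cite{KZ} under a lower Ricci bound. We start
from an almost parallel section on the region of bounded curvature. It is
obtained by cutting off the high curvature set and removing the holonomy with
Dirichlet's theorem, two devices taken from Donaldson--Sun \cite{DS}. We then
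evolve this section by the heat equation, using connections whose curvature is
a combination of the K\"ahler and Ricci forms solving the Hodge heat equation
up to the term $\theta$. Such a combination, and the cancellation of the Ricci
term in the Bochner formula for one-forms, underlie the scalar curvature
estimate in \cite{JS1}. The remaining curvature term is controlled by
integrating $\heat R=2|\Ric|^2$ against the heat kernel, an idea we take from
Bamler--Zhang \cite{BZ}.

In the second step, these sections give a Lipschitz map, at each scale $r$, to
a projective space of bounded dimension. The K\"ahler form is a multiple of the
pulled-back Fubini--Study form plus the differential of a one-form of size
$O(r)$. By Wirtinger's identity, the volume of a domain in a complex
submanifold is therefore a symplectic volume in projective space, up to a
boundary term. Choosing $r$ according to the volume of the domain reduces the
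problem to the isoperimetric theorem of Federer--Fleming \cite{FF}.

\subsection*{Organization}
Section~\ref{sec:sections} constructs the sections. Section~\ref{sec:iso}
derives the isoperimetric inequality and proves Theorem~\ref{thm:polarized}.
Section~\ref{sec:singular} removes the contribution of the base and proves
Theorem~\ref{thm:sobolev}. Corollary~\ref{cor:subvariety} and
Theorem~\ref{thm:fibers} are proved in Section~\ref{sec:fibers}.

\subsection*{Notations and conventions}
We have $\omega=g(J\cdot,\cdot)$, $[\rho]=2\pi c_1(X)$ and $\tr_\omega\omega=n$.
The codifferential is $\delta$, and $\heat=\partial_t-\Delta_{g_t}$. The
\emph{curvature form} of a unitary connection on a Hermitian line bundle $L$ is
the real two-form $\d\alpha$, where $\nabla=\d-\ii\,\alpha$ in a local unit
frame. Every closed real two-form in $2\pi c_1(L)$ arises in this way. Powers of
$L$ carry the induced connections.

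For $\tau<t$, let $\d\nu_{x,t;\tau}=K(x,t;\cdot,\tau)\,\d V_{g_\tau}$ be the
conjugate heat kernel measure based at $(x,t)$, and put
$\nu_{x,t;t}=\delta_x$. These are probability measures, and for smooth $w$,
\begin{equation}\label{eq:duality}
  \frac{\d}{\d\tau}\int_Xw\,\d\nu_{x,t;\tau}=\int_X\heat w\,\d\nu_{x,t;\tau}.
\end{equation}
The curvature radius $\rrm(x)$ of a time slice is the supremum of those $r$ for
which $|\mathrm{Rm}|<r^{-2}$ on $B(x,r)$. It is $1$-Lipschitz unless the slice
is flat, in which case it is infinite.

\section{Nonvanishing sections at all scales}\label{sec:sections}

Let $A\ge1$. We call $(X,\omega_t,\theta)$ an \emph{$A$-controlled flow} if
$(X,\omega_t)_{t\in[-2,0]}$ is a compact connected K\"ahler--Ricci flow
satisfying \eqref{eq:A1}, and $\theta$ is a time-independent closed real
$(1,1)$-form such that, with $e=\tr_{\omega_t}\theta$,
\begin{equation}\label{eq:A2}
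  0\le\theta\le A\omega_t,\qquad \heat e\le A-A^{-1}|\nabla e|^2 .
\end{equation}
For $\lambda\ge1$, the \emph{rescaling by $\lambda$} is
$(X,\lambda\omega_{t/\lambda},\lambda\theta)$, $t\in[-2,0]$. It is again
$A$-controlled. For the entropy condition this follows from Perelman's
monotonicity \cite{Perelman}, since
\[
  \mu(\lambda g_{-2/\lambda},\tau)=\mu(g_{-2/\lambda},\tau/\lambda)
  \ge\mu\bigl(g_{-2},2+(\tau-2)/\lambda\bigr)
\]
and $2+(\tau-2)/\lambda\in(0,4]$ for $\tau\in(0,4]$. In this section, constants
depend only on $n$ and $A$ unless we say otherwise.

\begin{proposition}\label{prop:sections}
There are an integer $q_0\ge1$ and a constant $D\ge1$ with the following
property. Let $(X,\omega_t,\theta)$ be $A$-controlled, and let $L$ be a
Hermitian line bundle with a unitary connection of curvature form
$\omega_0-\theta$. For every integer $m\ge1$ and every $x\in X$, there is a
smooth section $s$ of $L^{q_0m}$ with
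\[
  |s(x)|=1,\qquad \sup_X|\nabla s|_{g_0}\le D\sqrt m .
\]
\end{proposition}

\subsection{Heat kernel and curvature estimates}

We use the following results of Bamler.

\begin{lemma}\label{lem:known}
There is $C_0$ such that every $A$-controlled flow satisfies the following, for
all $x\in X$, $t\in[-1,0]$ and $0<r\le1$.
\begin{enumerate}
\item[\rm(i)] $C_0^{-1}r^{2n}\le\Vol_tB_t(x,r)\le C_0r^{2n}$.
\item[\rm(ii)] $\int_{B_t(x,r)}\rrm^{-3}\,\d V_{g_t}\le C_0r^{2n-3}$.
\item[\rm(iii)] $K(x,0;\cdot,-1)\le C_0$, and there is $z\in X$ with
$\int_Xd_{-1}(z,\cdot)^2\,\d\nu_{x,0;-1}\le C_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:A1} and \cite[Proposition~5.2]{BamHeat}, the pointed Nash entropy
is at least $-A$. Thus (i) follows from \cite[Theorems~6.1 and~8.1]{BamHeat}, and
(iii) from \cite[Theorem~7.1 and Proposition~3.12]{BamHeat}. Part (ii) is
\cite[Theorem~1.7]{BamBounded} with $\varepsilon=1/2$.
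\end{proof}

Both (i) and (ii) are scale invariant. After rescaling by $\lambda$, they
therefore hold for all $r\le\sqrt\lambda$ with the same $C_0$.

Now take $(X,\omega_t,\theta)$ and $L$ as in Proposition~\ref{prop:sections}.
Let $a\in(0,1]$ be a small number, to be fixed later. Rescale the flow by $1/a$
and keep the same notation for the rescaled objects. The given connection
$\nabla^0$ on $L$ then has curvature form $a(\omega_0-\theta)$. For
$t\in[-1,0]$, define
\begin{equation}\label{eq:connections}
  \sigma_t=\omega_t+2t\rho_t-\theta,\qquad
  \alpha_t=-2a\int_0^t\tau\,\delta_{g_\tau}\rho_\tau\,\d\tau,\qquad
  \nabla^t=\nabla^0-\ii\,\alpha_t .
\end{equation}

\begin{lemma}\label{lem:connections}
The connection $\nabla^t$ has curvature form $a\sigma_t$. There is $C_1$ such
that, for all $(y,t)\in X\times(-1,0]$,
\begin{equation}\label{eq:small-curvature}
  \int_{-1}^t\int_X
  \bigl(|a\sigma|^2+|\partial_\tau\alpha+a\,\delta\sigma|^2\bigr)
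  \,\d\nu_{y,t;\tau}\,\d\tau\le(C_1a)^2 .
\end{equation}
\end{lemma}

\begin{proof}
The Ricci form satisfies
$\partial_t\rho=\ii\,\partial\bar\partial R=-\d\delta\rho$. Together with
\eqref{eq:flow}, this gives $\partial_t\sigma=-2t\,\d\delta\rho$. Hence
$a\sigma_t=a\sigma_0+\d\alpha_t$, which is the first assertion.

Since $\omega_t$ is parallel,
\[
  \partial_t\alpha+a\,\delta\sigma=-a\,\delta\theta .
\]
For the closed $(1,1)$-form $\theta$, the K\"ahler identities give
$|\delta\theta|=|\nabla e|$. We also have $|\sigma|\le C(1+|\Ric|)$. Applying
\eqref{eq:duality} to $R$ and to $e$, and using $\heat R=2|\Ric|^2$,
\eqref{eq:A2} and $0\le e\le nA$, we obtain
\[
  \int_{-1}^t\int_X|\Ric|^2\,\d\nu_{y,t;\tau}\,\d\tau\le A,\qquad
  \int_{-1}^t\int_X|\nabla e|^2\,\d\nu_{y,t;\tau}\,\d\tau\le(n+1)A^2 .
\]
These bounds imply \eqref{eq:small-curvature}.
\end{proof}

\subsection{The heat equation for sections}

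\begin{lemma}\label{lem:heat}
Let $(g_t)_{t\in[-1,0]}$ be a Ricci flow on a closed manifold $X$. Let
$\nabla^t=\nabla^0-\ii\,\alpha_t$ be a smooth family of unitary connections on a
Hermitian line bundle, with curvature forms $F_t$, and put
$\xi=\partial_t\alpha+\delta F$. Suppose that $0<\epsilon\le1/6$ and
\begin{equation}\label{eq:heat-hyp}
  \int_{-1}^t\int_X\bigl(|F|^2+|\xi|^2\bigr)\,\d\nu_{y,t;\tau}\,\d\tau
  \le\epsilon^2\qquad\text{for all }(y,t)\in X\times(-1,0].
\end{equation}
Let $s$ be a smooth solution of $\partial_ts=\Delta s$, where $\Delta$ is the
connection Laplacian of $(g_t,\nabla^t)$, and assume $|s|\le1$ at time $-1$.
Then $|s|\le1$ and $|\nabla s|\le2$ at time $0$, and for every $x\in X$,
\begin{equation}\label{eq:heat-lower}
  |s(x,0)|^2\ge\int_X\bigl(|s|^2-4|\nabla s|\bigr)\,\d\nu_{x,0;-1}-12\epsilon .
\end{equation}
\end{lemma}

\begin{proof}
We have $\heat|s|^2=-2|\nabla s|^2$. Hence $|s|\le1$ at all times, and
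\eqref{eq:duality} gives
\begin{equation}\label{eq:energy}
  2\int_{-1}^t\int_X|\nabla s|^2\,\d\nu_{y,t;\tau}\,\d\tau
  =\int_X|s|^2\,\d\nu_{y,t;-1}-|s(y,t)|^2\le1 .
\end{equation}
Commuting derivatives with $[\nabla_l,\nabla_j]s=-\ii\,F_{lj}s$ yields
\[
  (\partial_t-\Delta)\nabla_js
  =-R_{jl}\nabla_ls+2\ii\,F_{lj}\nabla_ls-\ii\,\xi_js .
\]
In the evolution of $|\nabla s|^2$, the Ricci term cancels against the time
derivative of the metric. Therefore
\[
  \heat|\nabla s|^2\le-2|\nabla^2s|^2+4|F||\nabla s|^2+2|\xi||\nabla s| .
\]
For $\kappa>0$, the function $w=(|\nabla s|^2+\kappa^2)^{1/2}$ satisfies
$|\nabla w|\le|\nabla^2s|$, and so
\[
  \heat w\le2|F||\nabla s|+|\xi| .
\]
By \eqref{eq:heat-hyp}, \eqref{eq:energy} and Cauchy--Schwarz, the spacetime
integral of the right side against $\nu_{y,t;\tau}$ is at most
$(\sqrt2+1)\epsilon\le3\epsilon$. Apply \eqref{eq:duality} and let
$\kappa\to0$. For $-1\le\tau\le\tau'\le t$, we get
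\begin{equation}\label{eq:almost-monotone}
  \int_X|\nabla s|\,\d\nu_{y,t;\tau'}
  \le\int_X|\nabla s|\,\d\nu_{y,t;\tau}+3\epsilon .
\end{equation}
Take $\tau'=t$ and average over $\tau\in[-1,t]$. By \eqref{eq:energy},
\begin{equation}\label{eq:gradient}
  |\nabla s|(y,t)\le\frac1{\sqrt{2(t+1)}}+3\epsilon .
\end{equation}
In particular, $|\nabla s|\le2$ at time $0$.

Put $b=\int_X|\nabla s|\,\d\nu_{x,0;-1}$. We estimate one factor of
$|\nabla s|^2$ by \eqref{eq:gradient}, and the other by
\eqref{eq:almost-monotone} with basepoint $(x,0)$. This gives
\[
  2\int_{-1}^0\int_X|\nabla s|^2\,\d\nu_{x,0;\tau}\,\d\tau
  \le2(b+3\epsilon)(\sqrt2+3\epsilon)\le4b+12\epsilon .
\]
The identity in \eqref{eq:energy} at $(x,0)$ now proves \eqref{eq:heat-lower}.
\end{proof}

\subsection{Almost parallel sections}

We return to the flow rescaled by $1/a$ and to the connections
\eqref{eq:connections}.

\begin{lemma}\label{lem:initial}
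For every $\epsilon>0$ there are an integer $Q\ge1$ and $a_0\in(0,1]$, depending
only on $n$, $A$ and $\epsilon$, with the following property. If $a\le a_0$ and
$x\in X$, then for some integer $1\le q\le Q$ there is a smooth section $s$ of
$L^q$ with $|s|\le1$ and
\begin{equation}\label{eq:initial}
  \int_X\bigl(1-|s|^2+|\nabla s|\bigr)\,\d\nu_{x,0;-1}\le\epsilon .
\end{equation}
Here the metric and the connection are those at time $-1$.
\end{lemma}

\begin{proof}
We work at time $-1$ and write $\nu=\nu_{x,0;-1}$. We will choose constants
$\Lambda\ge1$, $\ell\in(0,1)$, $\kappa\in(0,1)$ and $a_0$, in this order. We
require $a_0\le(3\Lambda)^{-2}$, so that parts (i) and (ii) of
Lemma~\ref{lem:known} hold for radii up to $3\Lambda$.

Let $z$ be as in Lemma~\ref{lem:known}(iii). Choose smooth functions
$\zeta_1,\zeta_2:X\to[0,1]$ as follows. The first equals one on $B(z,\Lambda)$,
is supported in $B(z,2\Lambda)$, and has $|\nabla\zeta_1|\le2/\Lambda$. The
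second equals one on $\{\rrm\ge3\ell\}$, is supported in $\{\rrm>\ell\}$, and
has $|\nabla\zeta_2|\le1/\ell$. By Lemma~\ref{lem:known},
\[
  \nu\bigl(X\setminus B(z,\Lambda)\bigr)\le C_0\Lambda^{-2},\qquad
  \nu\bigl(B(z,2\Lambda)\cap\{\rrm<3\ell\}\bigr)\le C\Lambda^{2n}\ell^3 .
\]
Thus $\zeta=\zeta_1\zeta_2$ satisfies
\begin{equation}\label{eq:cutoff}
  \int_X\bigl(1-\zeta^2+|\nabla\zeta|\bigr)\,\d\nu
  \le C\Lambda^{-1}+C\Lambda^{2n}\ell^2 .
\end{equation}
Fix $\Lambda$, and then $\ell$, so that the right side is at most $\epsilon/2$.
From now on, $C'$ denotes constants that may also depend on $\Lambda$ and
$\ell$, but not on $\kappa$ or $a$.

Let $G=\supp\zeta$. For $p\in G$ we have $|\mathrm{Rm}|\le\ell^{-2}$ on
$B(p,\ell)$. By Lemma~\ref{lem:known}(i) and Cheeger--Gromov--Taylor \cite{CGT},
there is $\varrho=c(n,A)\ell\le\ell/6$ such that $\exp_p$ is a $2$-bi-Lipschitz
diffeomorphism onto $B(p,6\varrho)$ from the ball of the same radius in $T_pX$.
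Let $p_1,\dots,p_N$ be a maximal $\varrho$-separated subset of $G$. The volume
bounds give $N\le N_0(n,A,\Lambda,\ell)$.

Let $v_j$ be a unit section of $L$ on $B(p_j,6\varrho)$ that is parallel along
the geodesics from $p_j$. On this ball the curvature form $a\sigma_{-1}$ has
norm at most $Ca\ell^{-2}$. Integrating it along the radial geodesics gives
\[
  |\nabla v_j|\le C'a .
\]
If $d(p_i,p_j)<4\varrho$, then $v_j=u_{ij}v_i$ on $B(p_i,2\varrho)$, where
$|u_{ij}|=1$ and $|\d u_{ij}|\le C'a$. There are at most $N_0^2$ such pairs. By
Dirichlet's theorem on simultaneous approximation, there is an integer $q$ with
\[
  1\le q\le Q:=\lceil2\pi/\kappa\rceil^{N_0^2},\qquad
  |u_{ij}(p_i)^q-1|\le\kappa\quad\text{for all these pairs}.
\]
It follows that
\begin{equation}\label{eq:transition}
  |v_j^q-v_i^q|\le\kappa+C'Qa\qquad\text{on }B(p_i,2\varrho).
\end{equation}

Choose smooth functions $\chi_j\ge0$ supported in $B(p_j,2\varrho)$, such that
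$\sum_j\chi_j=1$ and $\sum_j|\nabla\chi_j|\le C'$ near $G$. Put
$v=\sum_j\chi_jv_j^q$. At a point of $G\cap B(p_i,2\varrho)$, only indices with
$d(p_i,p_j)<4\varrho$ contribute, and
\[
  v-v_i^q=\sum_j\chi_j(v_j^q-v_i^q),\qquad
  \nabla v=\sum_j\d\chi_j\otimes(v_j^q-v_i^q)+\sum_j\chi_j\nabla v_j^q .
\]
By \eqref{eq:transition}, we have $|v|\le1$ and
$1-|v|^2+|\nabla v|\le C'(\kappa+Qa)$ on $G$. Hence $s=\zeta v$ is a smooth
section on $X$ with $|s|\le1$, and
\[
  1-|s|^2+|\nabla s|\le1-\zeta^2+|\nabla\zeta|+C'(\kappa+Qa).
\]
Choose $\kappa$ with $C'\kappa\le\epsilon/4$. This determines $Q$. Finally
choose $a_0$ with $C'Qa_0\le\epsilon/4$. Then \eqref{eq:initial} follows from
\eqref{eq:cutoff}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sections}]
Consider first $m=1$. Let $\epsilon=1/64$, take $Q$ and $a_0$ from
Lemma~\ref{lem:initial}, and fix $a=\min\{a_0,\epsilon/(C_1Q)\}$. Rescale by
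$1/a$, and let $s$ be the section of $L^q$ given by Lemma~\ref{lem:initial}.
By Lemma~\ref{lem:connections}, the induced connections on $L^q$ satisfy
\eqref{eq:heat-hyp}, because $C_1qa\le\epsilon$. Evolve $s$ by the heat equation
from time $-1$ to time $0$. Lemma~\ref{lem:heat} and \eqref{eq:initial} give, at
time $0$,
\[
  |s|\le1,\qquad |\nabla s|\le2,\qquad |s(x)|^2\ge1-16\epsilon=\tfrac34 .
\]
In the original metric $g_0$, the gradient is at most $2a^{-1/2}$. Put
$q_0=Q!$. The section $s^{q_0/q}$ of $L^{q_0}$ has norm at least $2^{-q_0}$ at
$x$ and gradient at most $2q_0a^{-1/2}$. Dividing by its norm at $x$ proves the
case $m=1$, with $D=2^{q_0+1}q_0a^{-1/2}$.

For general $m$, the rescaling of the original flow by $m$ is $A$-controlled,
and $L^m$ has curvature form $m\omega_0-m\theta$. The case already proved gives
a section of $L^{q_0m}$ whose gradient is at most $D$ with respect to $mg_0$.
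\end{proof}

\section{The isoperimetric inequality}\label{sec:iso}

This section concerns a single compact K\"ahler manifold $(X,\omega)$ of
dimension $n$. Let $W\subset X$, and let $U$ be an open set containing $B(x,1)$
for every $x\in W$. Let $L\to U$ be a Hermitian line bundle with a unitary
connection of curvature form $\omega$. We assume that, for some integer
$q_0\ge1$ and some $D\ge1$, the following conditions hold.
\begin{enumerate}
\item[(V)] $D^{-1}r^{2n}\le\Vol B(x,r)\le Dr^{2n}$ for all $x\in X$ and
$0<r\le1$.
\item[(S)] For every $x\in W$ and every integer $m\ge1$, there is a smooth
section $s$ of $L^{q_0m}$ on $B(x,m^{-1/2})$ with $|s(x)|=1$ and
$|\nabla s|\le D\sqrt m$.
\end{enumerate}
Here constants depend only on $n$, $q_0$ and $D$.

\begin{proposition}\label{prop:iso}
Assume {\rm(V)} and {\rm(S)}. Let $\iota:M\to X$ be a holomorphic immersion with
$\dim M=k\ge1$. If $u\in C_c^\infty(M)$ and $\iota(\supp u)\subset W$, then
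\begin{equation}\label{eq:local-sobolev}
  \Bigl(\int_M|u|^{\frac{2k}{2k-1}}\Bigr)^{\frac{2k-1}{2k}}
  \le C\int_M\bigl(|\nabla u|+|u|\bigr).
\end{equation}
\end{proposition}

\subsection{Maps to projective space}

We normalize the Fubini--Study form $\omega_\FS$ on $\mathbb P^N$ so that its
pullback to the unit sphere in $\mathbb C^{N+1}$ is
$\d\,\mathrm{Im}\sum_c\bar z_c\,\d z_c$.

\begin{lemma}\label{lem:map}
There is an integer $N>n$, depending only on $n$ and $D$, with the following
property. For every integer $m\ge1$, there are a smooth map $\Psi$ to
$\mathbb P^N$ and a smooth real one-form $\beta$, both defined on a neighborhood
of $W$, such that, with $r=m^{-1/2}$,
\begin{equation}\label{eq:decomposition}
  \omega=q_0^{-1}r^2\,\Psi^*\omega_\FS+\d\beta,\qquad
  |\d\Psi|\le C/r,\qquad |\beta|\le Cr .
\end{equation}
\end{lemma}

\begin{proof}
Let $r'=r/(8D)$, and let $\{x_j\}$ be a maximal $r'$-separated subset of $W$.
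The section $s_j$ given by (S) at $x_j$ satisfies $3/4\le|s_j|\le5/4$ on
$B(x_j,2r')$. Choose a smooth cutoff $0\le\chi_j\le1$ that equals one on
$B(x_j,r')$, is supported in $B(x_j,2r')$, and has $|\nabla\chi_j|\le2/r'$.

By (V), each ball $B(x_j,2r')$ meets at most $N$ of the others, where
$N=N(n,D)$ may be taken larger than $n$. We can therefore color the indices with
colors $0,\dots,N$ so that balls of the same color are disjoint. Let $S_c$ be
the sum of the sections $\chi_js_j$ of color $c$, and put $S=(S_0,\dots,S_N)$.
On the neighborhood $\bigcup_jB(x_j,r')$ of $W$, we have $|S|\ge3/4$ and
$|\nabla S|\le C/r$. Thus $\hat S=S/|S|$ satisfies $|\nabla\hat S|\le C/r$. The
map $\Psi=[S_0:\dots:S_N]$ is well defined there, and
$|\d\Psi|\le C|\nabla\hat S|$.

In a local unit frame of $L^{q_0m}$, write $\hat S=(z_0,\dots,z_N)$ and
$\nabla=\d-\ii\,\alpha$, so that $\d\alpha=q_0m\,\omega$. The one-form
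\[
  \vartheta=\mathrm{Im}\sum_c\bar z_c\,\nabla z_c
           =\mathrm{Im}\sum_c\bar z_c\,\d z_c-\alpha
\]
does not depend on the frame. It satisfies $|\vartheta|\le|\nabla\hat S|$ and
$\d\vartheta=\Psi^*\omega_\FS-q_0m\,\omega$. Take $\beta=-\vartheta/(q_0m)$.
\end{proof}

We write $\mass$ for the mass of a current.

\begin{lemma}\label{lem:FF}
For $N>k\ge1$ there are $\epsilon_0>0$ and $C$, depending only on $N$, such that
every integral $2k$-current $\Sigma$ in $\mathbb P^N$ with
$\mass(\Sigma),\mass(\partial\Sigma)\le\epsilon_0$ satisfies
\[
  |\Sigma(\omega_\FS^k)|\le C\,\mass(\partial\Sigma)^{\frac{2k}{2k-1}} .
\]
\end{lemma}

\begin{proof}
In a fixed compact Riemannian manifold, an integral cycle $\Gamma$ of dimension
$l\ge1$ and sufficiently small mass bounds an integral current of mass at most
$C\mass(\Gamma)^{(l+1)/l}$; see \cite{FF} and \cite[4.4.2]{Federer}. Thus
$\partial\Sigma=\partial\Sigma'$ with
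$\mass(\Sigma')\le C\mass(\partial\Sigma)^{2k/(2k-1)}$. If $\epsilon_0$ is small,
the cycle $\Sigma-\Sigma'$ also has small mass, so it is a boundary. Since
$\omega_\FS^k$ is closed, $\Sigma(\omega_\FS^k)=\Sigma'(\omega_\FS^k)$.
\end{proof}

\subsection{The choice of scale}

\begin{proof}[Proof of Proposition~\ref{prop:iso}]
Let $\Omega\subset M$ be a compact domain with smooth, possibly empty, boundary
and with $\iota(\Omega)\subset W$. Write $V>0$ for its volume and $P$ for the
volume of its boundary. We claim that
\begin{equation}\label{eq:isoperimetric}
  V^{\frac{2k-1}{2k}}\le C(P+V).
\end{equation}

For an integer $m\ge1$, take $r$, $\Psi$ and $\beta$ from Lemma~\ref{lem:map},
and put $\tilde\omega=q_0^{-1}r^2\Psi^*\omega_\FS$. Then $|\tilde\omega|\le C$
and
\[
  \omega^k-\tilde\omega^k
  =\d\Bigl(\beta\wedge\sum_{j=0}^{k-1}\omega^j\wedge\tilde\omega^{k-1-j}\Bigr).
\]
Since $\iota$ is holomorphic, $k!\,V=\int_\Omega\iota^*\omega^k$. Let
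$\Sigma=(\Psi\circ\iota)_*[\Omega]$. Stokes' theorem and
\eqref{eq:decomposition} give
\begin{equation}\label{eq:stokes}
\begin{gathered}
  V\le Cr^{2k}|\Sigma(\omega_\FS^k)|+CrP,\\
  \mass(\Sigma)\le C_2r^{-2k}V,\qquad
  \mass(\partial\Sigma)\le C_2r^{1-2k}P .
\end{gathered}
\end{equation}

Fix $\epsilon\in(0,1]$ with $C_2\epsilon\le\epsilon_0$. If $V>\epsilon$, then
\eqref{eq:isoperimetric} is immediate. Otherwise choose
$m=\lfloor(\epsilon/V)^{1/k}\rfloor\ge1$, so that
\begin{equation}\label{eq:scale}
  2^{-k}\epsilon r^{2k}\le V\le\epsilon r^{2k}.
\end{equation}
If $P\ge\epsilon r^{2k-1}$, then \eqref{eq:isoperimetric} follows from the upper
bound in \eqref{eq:scale}. If $P<\epsilon r^{2k-1}$, both masses in
\eqref{eq:stokes} are at most $\epsilon_0$, and Lemma~\ref{lem:FF} yields
\[
  V\le CP^{\frac{2k}{2k-1}}+CrP\le CrP\le CV^{\frac1{2k}}P .
\]
The last step uses the lower bound in \eqref{eq:scale}. This proves the claim.

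For almost every $h>0$, the set $\Omega_h=\{|u|\ge h\}$ is empty or is a domain
of the above kind. By Minkowski's inequality, the left side of
\eqref{eq:local-sobolev} is at most
$\int_0^\infty\Vol(\Omega_h)^{(2k-1)/2k}\,\d h$. We conclude by
\eqref{eq:isoperimetric} and the coarea formula.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:polarized}]
We may assume $A\ge1$. The flow is $A$-controlled with $\theta=0$, and $L$ has a
unitary connection of curvature form $\omega_0$. Take $W=U=X$. Condition (V) is
Lemma~\ref{lem:known}(i), and condition (S) follows from
Proposition~\ref{prop:sections}. Hence Proposition~\ref{prop:iso} applies.
\end{proof}

\section{The Sobolev inequality near the singular time}\label{sec:singular}

We return to the flow \eqref{eq:flow} on $[0,T)$. For the rest of the paper,
constants may depend on this flow, but not on the time or on the subvariety.

Choose finitely many open sets $Y_j'\Subset Y_j\subset Y$ such that the $Y_j'$
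cover $Y$ and each $Y_j$ is a closed analytic subset of the unit ball of some
$\mathbb C^{N_j}$. We may arrange that $\eta|_{Y_j}$ is the restriction of a
K\"ahler form $\d\gamma_j$, where $\gamma_j$ is a smooth real one-form on a
neighborhood of the closed ball. Put $U_j=\Phi^{-1}(Y_j)$ and
$W_j=\Phi^{-1}(Y_j')$, and let $\Phi_j:U_j\to\mathbb C^{N_j}$ be the induced map.
By \eqref{eq:typeI},
\begin{equation}\label{eq:schwarz}
  |\d\Phi_j|_{g_t}\le C .
\end{equation}
For $t_0$ close to $T$, define
\begin{equation}\label{eq:rescale}
  \lambda=\frac1{2(T-t_0)},\qquad
  \hat\omega_t=\lambda\omega_{t_0+t/\lambda},\qquad
  \hat\theta=\lambda\theta,\qquad t\in[-2,0].
\end{equation}

\begin{lemma}\label{lem:rescaled}
There are $A\ge1$ and $t_*<T$ such that, for all $t_0\in[t_*,T)$, the flow
$(X,\hat\omega_t,\hat\theta)$ is $A$-controlled and
$[\hat\omega_0-\hat\theta]=2\pi c_1(K_X^{-1})$.
\end{lemma}

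\begin{proof}
Take $t_*\ge4T/5$ so large that $\lambda\ge1$. The class identity is
\eqref{eq:class}. The bounds for the scalar curvature and for $\hat\theta$
follow from \eqref{eq:typeI}. By Perelman's monotonicity, the entropy in
\eqref{eq:A1} is at least $\inf_{0<\tau\le T+2}\mu(g_0,\tau)>-\infty$.

It remains to check the differential inequality in \eqref{eq:A2}. Let
$e=\tr_{\omega_t}\theta$. The metric $\d\gamma_j$ has bounded curvature on the
unit ball, so the parabolic Chern--Lu formula for $\Phi_j$ gives
\[
  \heat e\le-c\,|\nabla\d\Phi_j|^2+Ce^2,\qquad
  |\nabla e|^2\le Ce\,|\nabla\d\Phi_j|^2
\]
on $U_j$; compare \cite[Lemma~4.1]{JST}. Since $e\le C$, we obtain
$\heat e\le C-C^{-1}|\nabla e|^2$ on $X\times[0,T)$. This inequality is
preserved by \eqref{eq:rescale}, as $\lambda\ge1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sobolev}]
Let $t_0\in[t_*,T)$, and work with the metric $\hat g_0=\lambda g_{t_0}$. By
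Lemma~\ref{lem:rescaled}, the bundle $L=K_X^{-1}$ has a unitary connection
$\nabla$ with curvature form $\hat\omega_0-\hat\theta$, to which
Proposition~\ref{prop:sections} applies. On $U_j$, the connection
\[
  \nabla'=\nabla-\ii\,\lambda\,\Phi_j^*\gamma_j
\]
has curvature form $\hat\omega_0$. By \eqref{eq:schwarz},
$|\d\Phi_j|_{\hat g_0}\le C\lambda^{-1/2}$. After increasing $t_*$, we therefore
have $B(x,1)\subset U_j$ for all $x\in W_j$.

We verify (S) for $\nabla'$. Fix $x\in W_j$ and $m\ge1$, put $r=m^{-1/2}$, and
let $s$ be the section given by Proposition~\ref{prop:sections}. Let $\phi$ be
the real linear function on $\mathbb C^{N_j}$ whose differential agrees with
$\gamma_j$ at $\Phi_j(x)$. The image of $B(x,r)$ lies within distance
$C\lambda^{-1/2}r$ of $\Phi_j(x)$. Hence, on $B(x,r)$,
\[
  \bigl|\lambda\,\Phi_j^*(\d\phi-\gamma_j)\bigr|
  \le\lambda\cdot C\lambda^{-1/2}r\cdot C\lambda^{-1/2}\le Cr .
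\]
The section $s'=\exp(\ii\,q_0m\lambda\,\phi\circ\Phi_j)\,s$ has $|s'(x)|=1$.
Since $|s|\le1+D$ on $B(x,r)$, it satisfies there
\[
  |\nabla's'|
  =\bigl|\nabla s+\ii\,q_0m\lambda\,\Phi_j^*(\d\phi-\gamma_j)\,s\bigr|
  \le D\sqrt m+Cmr\le C\sqrt m .
\]
Thus (S) holds on $W_j$ with uniform constants. Condition (V) holds by
Lemma~\ref{lem:known}(i).

Let $\{\psi_j\}$ be a fixed smooth partition of unity on $Y$ subordinate to
$\{Y_j'\}$. By \eqref{eq:schwarz}, the functions $\psi_j\circ\Phi$ have
uniformly bounded gradient with respect to $\hat g_0$. Apply
Proposition~\ref{prop:iso} to each $(\psi_j\circ\Phi\circ\iota)u$, where
$\iota:M\to X$ is the immersion, and sum over $j$. This gives
\eqref{eq:local-sobolev} for $\hat g_0$ and all $u\in C_c^\infty(M)$. Scaling
back yields \eqref{eq:sobolev} at time $t_0$.

For $t\le t_*$, the metrics $g_t$ are uniformly equivalent to $g_0$. Embed
$(X,g_0)$ isometrically in a Euclidean space. Complex submanifolds are minimal
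in $(X,g_0)$, so their Euclidean mean curvature is uniformly bounded, and
\eqref{eq:sobolev} follows from the inequality of Michael--Simon \cite{MS}.
\end{proof}

\section{Intrinsic geometry of the fibers}\label{sec:fibers}

In this section we write $\tau=T-t$.

\subsection{Volume and diameter of subvarieties}

The passage from a Sobolev inequality to a diameter bound is classical; compare
Topping \cite{Topping}. We include it because $Z_\reg$ may be incomplete.

\begin{proof}[Proof of Corollary~\ref{cor:subvariety}]
The manifold $Z_\reg$ is connected and has finite volume. We first show that
\eqref{eq:sobolev} holds for every bounded Lipschitz function $u$ on
$(Z_\reg,g_t)$. The singular set of $Z$ is compact and has vanishing
$(2k-1)$-dimensional Hausdorff measure. Given $\kappa>0$, cover it by finitely
many ambient balls $B(x_i,r_i)$ with $\sum_ir_i^{2k-1}\le\kappa$. Let $\chi_i$
vanish on $B(x_i,r_i)$, equal one outside $B(x_i,2r_i)$, and be
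$r_i^{-1}$-Lipschitz with values in $[0,1]$. Put $\chi=\min_i\chi_i$. For fixed
$Z$ and $t$, Lelong's monotonicity formula gives
$\Vol(Z\cap B(x,r))\le C_{Z,t}r^{2k}$. Hence
\[
  \int_{Z_\reg}\bigl(|\nabla\chi|+1-\chi\bigr)\longrightarrow0
  \qquad\text{as }\kappa\to0 .
\]
The function $\chi u$ is Lipschitz with compact support in $Z_\reg$, so it
satisfies \eqref{eq:sobolev} by smooth approximation. Letting $\kappa\to0$ gives
the inequality for $u$, with the same constant.

Fix $x\in Z_\reg$. Let $f$ be the intrinsic distance from $x$ in $Z_\reg$, and
let $V(r)=\Vol\{f<r\}>0$. Apply \eqref{eq:sobolev} to
$u=\min\{1,h^{-1}(r+h-f)_+\}$ and let $h\to0$. For almost every $r>0$,
\[
  V(r)^{1-\frac1{2k}}\le C\bigl(V'(r)+\tau^{-1/2}V(r)\bigr).
\]
If $V(r)\le(2C)^{-2k}\tau^k$, the last term can be absorbed on all of $(0,r)$,
and $(V^{1/2k})'\ge(4kC)^{-1}$ almost everywhere there. Since $V$ is
nondecreasing, it follows in either case that
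\begin{equation}\label{eq:noncollapsing}
  V(r)\ge c\,r^{2k},\qquad 0<r\le\sqrt\tau .
\end{equation}

Suppose that $f$ takes the value $d$. By connectedness, it takes each value
$2j\sqrt\tau$ with $j$ an integer and $0\le j\le d/(2\sqrt\tau)$. The intrinsic
balls of radius $\sqrt\tau$ about corresponding points are disjoint, and there
are at least $d/(2\sqrt\tau)$ of them. By \eqref{eq:noncollapsing},
$c\,\tau^kd/(2\sqrt\tau)\le\Vol_t(Z)$, which is \eqref{eq:diam-vol}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:fibers}}

Let $\mathcal Z_y$ be the set of positive-dimensional irreducible components of
$X_y$. The volume of each component is taken in its own dimension.

\begin{lemma}\label{lem:volume}
There is a constant $C$ such that, for all $y\in Y$ and $t\in[0,T)$,
\[
  \sum_{Z\in\mathcal Z_y}\tau^{-\dim Z}\Vol_t(Z)\le C .
\]
\end{lemma}

\begin{proof}
By \eqref{eq:class}, $[\omega_t]=(\tau/T)[\omega_0]+(t/T)[\theta]$. Since
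$\theta$ restricts to zero on $Z\in\mathcal Z_y$, we have
$\Vol_t(Z)=(\tau/T)^{\dim Z}\Vol_0(Z)$. It therefore suffices to bound
$\sum_Z\Vol_0(Z)$.

We prove this bound for $y$ in an irreducible analytic subset $Y'\subset Y$, by
induction on $\dim Y'$. The case of a point is clear. Let $E_1,\dots,E_l$ be the
irreducible components of $\Phi^{-1}(Y')$. Let $Y''$ be the union of the
singular locus of $Y'$, the images of those $E_i$ that do not map onto $Y'$, and
the images of the nonflat loci of the remaining maps $E_i\to Y'$. By Remmert's
proper mapping theorem and generic flatness \cite{Frisch}, $Y''$ is a proper
analytic subset of $Y'$.

Over the connected manifold $Y'\setminus Y''$, each remaining $E_i$ is proper
and flat. Its fibers have pure dimension, and their fundamental cycles form a
continuous family \cite{Barlet}. Their volumes, counted with multiplicity, are
thus constant. Every component of $X_y$ is a component of one of these fibers,
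so the bound holds on $Y'\setminus Y''$. The induction hypothesis applies to
each of the finitely many components of $Y''$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fibers}]
Let $\dim X_y>0$. Since $X_y$ is connected, it is the union of the members of
$\mathcal Z_y$. By \eqref{eq:diam-vol} and Lemma~\ref{lem:volume},
\begin{equation}\label{eq:sum-diam}
  \sum_{Z\in\mathcal Z_y}\diam(Z_\reg,g_t)\le C\sqrt\tau .
\end{equation}
In particular, each term satisfies the asserted bound. Through every point of
$Z$ there is a holomorphic disk in $Z$ that is not contained in the singular
set. Hence every point of $Z$ is joined to $Z_\reg$ by arbitrarily short paths
in $Z$, and the $d_{y,t}$-diameter of $Z$ is at most $\diam(Z_\reg,g_t)$. Any
two points of $X_y$ are linked by a chain of distinct components in which
consecutive members meet. Thus \eqref{eq:sum-diam} gives the upper bound in
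\eqref{eq:fibers}.

For the lower bound, first let $t=t_0\ge t_*$ and use the rescaling
\eqref{eq:rescale}. Fix $x\in X_y$. The section given by
Proposition~\ref{prop:sections} with $m=1$ has no zeros on the $\hat g_0$-ball
$B(x,1/D)$, so $\hat\omega_0-\hat\theta$ is exact there. If $X_y$ were contained
in this ball, then for $Z\in\mathcal Z_y$ of dimension $k$, Stokes' theorem would
give
\[
  0<\int_Z\hat\omega_0^k=\int_Z(\hat\omega_0-\hat\theta)^k=0 .
\]
Therefore $\diam(X_y,d_t)\ge D^{-1}\sqrt{2\tau}$. For $t\le t_*$, the lower bound
holds because a compact analytic set of positive dimension cannot lie in a
coordinate ball.

It remains to prove precompactness. The space $(X_y,d_{y,t})$ is complete, since
$X_y$ is closed in $X$. Let $0<\epsilon\le1$, and suppose that
$x_1,\dots,x_l\in X_y$ have mutual $d_{y,t}$-distances greater than
$4\epsilon\sqrt\tau$. Move each $x_i$ by less than $\epsilon\sqrt\tau$ into the
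regular part of a component $Z_i$. The intrinsic balls of radius
$\epsilon\sqrt\tau$ in $(Z_i)_\reg$ about the new points are pairwise disjoint.
By \eqref{eq:noncollapsing}, each contributes at least $c\,\epsilon^{2n}$ to the
sum in Lemma~\ref{lem:volume}. Hence $l\le C\epsilon^{-2n}$. The rescaled fibers
are thus compact, uniformly bounded and uniformly totally bounded, and Gromov's
criterion completes the proof.
\end{proof}

\begingroup
\small
\begin{thebibliography}{99}

\bibitem{BamBounded} R.~H.~Bamler, \emph{Convergence of Ricci flows with bounded
scalar curvature}, Ann. of Math. (2) \textbf{188} (2018), 753--831;
arXiv:1603.05235.

\bibitem{BamHeat} R.~H.~Bamler, \emph{Entropy and heat kernel bounds on a Ricci
flow background}, arXiv:2008.07093.

\bibitem{BZ} R.~H.~Bamler and Q.~S.~Zhang, \emph{Heat kernel and curvature
bounds in Ricci flows with bounded scalar curvature}, Adv. Math. \textbf{319}
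(2017), 396--450.

\bibitem{Barlet} D.~Barlet, \emph{Espace analytique r\'eduit des cycles
analytiques complexes compacts d'un espace analytique complexe de dimension
finie}, Lecture Notes in Math. \textbf{482}, Springer, 1975, 1--158.

\bibitem{Brendle} S.~Brendle, \emph{Sobolev inequalities in manifolds with
nonnegative curvature}, Comm. Pure Appl. Math. \textbf{76} (2023), 2192--2218.

\bibitem{CGT} J.~Cheeger, M.~Gromov and M.~Taylor, \emph{Finite propagation
speed, kernel estimates for functions of the Laplace operator, and the geometry
of complete Riemannian manifolds}, J. Differential Geom. \textbf{17} (1982),
15--53.

\bibitem{DS} S.~Donaldson and S.~Sun, \emph{Gromov--Hausdorff limits of K\"ahler
manifolds and algebraic geometry}, Acta Math. \textbf{213} (2014), 63--106.

\bibitem{Federer} H.~Federer, \emph{Geometric Measure Theory}, Springer, 1969.

\bibitem{FF} H.~Federer and W.~H.~Fleming, \emph{Normal and integral currents},
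Ann. of Math. (2) \textbf{72} (1960), 458--520.

\bibitem{Fong} F.~T.-H.~Fong, \emph{On the collapsing rate of the
K\"ahler--Ricci flow with finite-time singularity}, arXiv:1112.5987.

\bibitem{Frisch} J.~Frisch, \emph{Points de platitude d'un morphisme d'espaces
analytiques complexes}, Invent. Math. \textbf{4} (1967), 118--138.

\bibitem{FuZhang} X.~Fu and S.~Zhang, \emph{The K\"ahler--Ricci flow on Fano
bundles}, arXiv:1610.03366.

\bibitem{HX} C.~Hacon and L.~Xie, \emph{On the K\"ahler MMP and the
transcendental base-point-free theorem}, arXiv:2607.24986.

\bibitem{HS} D.~Hoffman and J.~Spruck, \emph{Sobolev and isoperimetric
inequalities for Riemannian submanifolds}, Comm. Pure Appl. Math. \textbf{27}
(1974), 715--727.

\bibitem{JSb} W.~Jian and J.~Song, \emph{Finite-time singularities of the
K\"ahler--Ricci flow on Fano bundles II}, arXiv:2609.20513.

\bibitem{JS1} W.~Jian and J.~Song, \emph{Type I estimates for the
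K\"ahler--Ricci flow I}, arXiv:2609.39620.

\bibitem{JS2} W.~Jian and J.~Song, \emph{Type I estimates for the
K\"ahler--Ricci flow II}, arXiv:2610.22941.

\bibitem{JST} W.~Jian, J.~Song and G.~Tian, \emph{Finite time singularities of
the K\"ahler--Ricci flow}, arXiv:2310.07945.

\bibitem{LTZ} Y.~Li, G.~Tian and X.~Zhu, \emph{Singular limits of
K\"ahler--Ricci flow on Fano $G$-manifolds}, Amer. J. Math. \textbf{146} (2024).

\bibitem{MaWu} H.~Ma and J.~Wu, \emph{Sobolev inequalities in manifolds with
nonnegative intermediate Ricci curvature}, arXiv:2303.09285.

\bibitem{MS} J.~H.~Michael and L.~M.~Simon, \emph{Sobolev and mean-value
inequalities on generalized submanifolds of $\mathbb R^n$}, Comm. Pure Appl.
Math. \textbf{26} (1973), 361--379.

\bibitem{Perelman} G.~Perelman, \emph{The entropy formula for the Ricci flow and
its geometric applications}, arXiv:math/0211159.

\bibitem{SesumTian} N.~\v{S}e\v{s}um and G.~Tian, \emph{Bounding scalar
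curvature and diameter along the K\"ahler Ricci flow (after Perelman)}, J. Inst.
Math. Jussieu \textbf{7} (2008), 575--587.

\bibitem{Shen} X.~S.~Shen, \emph{The K\"ahler--Ricci flow, holomorphic vector
fields and Fano bundles}, arXiv:2004.00042.

\bibitem{SSW} J.~Song, G.~Sz\'ekelyhidi and B.~Weinkove, \emph{The
K\"ahler--Ricci flow on projective bundles}, Int. Math. Res. Not. IMRN (2013),
243--257.

\bibitem{TianZhang} G.~Tian and Q.~S.~Zhang, \emph{Isoperimetric inequality
under K\"ahler Ricci flow}, arXiv:1203.1400.

\bibitem{Topping} P.~Topping, \emph{Relating diameter and mean curvature for
submanifolds of Euclidean space}, Comment. Math. Helv. \textbf{83} (2008),
539--546.

\bibitem{KZ} K.~Zhang, \emph{Some refinements of the partial $C^0$ estimate},
arXiv:1911.11328.

\end{thebibliography}
\endgroup

\end{document}
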